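\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\IL}{\mathcal{I}_\Lambda}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\eb}{\bar\varepsilon}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Singular sets for rough integrands and two phases]{Singular sets in quasilinear Alt--Caffarelli problems with rough integrands and two phases}
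\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study minimizers of $\int_\Omega\Phi(\nabla u)+\chi_{\{u>0\}}$, assuming only two-sided bounds on $D^2\Phi$ and nothing on the sign of $u$. We prove that minimizers are locally Lipschitz, and that the free boundary is $C^{1,\gamma}$ outside a closed set of Minkowski codimension at least $2+\eta$, where $\eta>0$ depends only on the dimension and the ellipticity. De Rosa, Neumayer and Yu obtained this codimension for nonnegative minimizers when $D^2\Phi$ is H\"older continuous on an annulus, and left open the case of $C^{1,1}$ integrands, even with $\eta=0$. Our proof is based on a Hardy inequality, and it applies equally to integrands of $p$-Laplace and Orlicz type.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain and let $\Phi$ be a convex function on $\R^n$. This paper concerns minimizers of the \textit{quasilinear Alt--Caffarelli energy}
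\begin{equation}\label{eq:energy}
\E^\Phi(u;\Omega):=\int_\Omega\Phi(\na u)+\chi_{\{u>0\}}
\end{equation}
and their free boundaries $\Gamma(u):=\partial\{u>0\}\cap\Omega$. Nonnegative minimizers solve the one-phase problem of Alt and Caffarelli \cite{AC}, and sign-changing ones solve the two-phase problem of Alt, Caffarelli and Friedman \cite{ACF}. We write
\[
\Gamma(u)=\Reg(u)\cup\Sing(u),
\]
where a point is regular if, near it and after a rotation, $\{u>0\}$ is the epigraph of a $C^1$ function.

For $\Phi(p)=|p|^2$, the monotonicity formulas of \cite{ACF,W} reduce the study of $\Sing(u)$ to the classification of one-phase cones. By \cite{OA,DJ}, the optimal codimension in the one-phase problem is seven. For quasilinear one-phase energies, regularity near flat points and geometric estimates go back to \cite{ACFq,DP,PV,MW}. No comparable reduction to cones is available for them.

De Rosa, Neumayer and Yu \cite[Theorem 1.3]{DNY} recently proved that $\Hm^{n-2-\eta}(\Sing(u))=0$ under three hypotheses: $\Phi$ is uniformly convex and $C^{1,1}$, the Hessian $D^2\Phi$ is H\"older continuous on a suitable annulus, and $u\ge0$. Their exponent $\eta$ depends on the H\"older exponent and on the H\"older norm. In \cite[Remark 6.3]{DNY} they ask whether $\e$-regularity, and with it the weaker bound $\Hm^{n-2}(\Sing(u))=0$, holds without any continuity of $D^2\Phi$.

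Less is known when $u$ changes sign. For the $p$-Laplacian, Dipierro and Karakhanyan \cite{DK} proved Lipschitz continuity and $\Hm^{n-1}(\Sing(u))=0$. Flatness theorems and Lipschitz bounds for related two-phase problems can be found in \cite{BF,FL,X1}. We are not aware of any dimension estimate for sign-changing minimizers with a general integrand, even a smooth one.

In this article we remove both the continuity of $D^2\Phi$ and the sign condition. Given $\Lambda\ge1$, we write $\Phi\in\IL$ if the following hold for some function $g:(0,\infty)\to(0,\infty)$:
\begin{enumerate}
\item $\Phi\in C^1(\R^n)\cap C^{1,1}_{\rm loc}(\R^n\setminus\{0\})$ and $\Phi\ge\Phi(0)=0$;
\item $g(1)=1$, $t^{-1/\Lambda}g(t)$ is nondecreasing, and $t^{-\Lambda}g(t)$ is nonincreasing;
\item for a.e.\ $p\in\R^n$ and all $\xi\in\R^n$,
\begin{equation}\label{eq:ell}
\frac1\Lambda\frac{g(|p|)}{|p|}|\xi|^2\le D^2\Phi(p)[\xi,\xi]\le\Lambda\frac{g(|p|)}{|p|}|\xi|^2 .
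\end{equation}
\end{enumerate}
A constant is \textit{universal} if it depends only on $n$ and $\Lambda$.

\begin{remark}
The main case is $g(t)=t$. Then $\Phi$ is an arbitrary uniformly convex $C^{1,1}$ function, since subtracting an affine function from $\Phi$ does not change the minimizers. Other choices of $g$ give the $p$-Laplace energies of \cite[Theorem 1.6]{DNY} and the anisotropic Orlicz energies proposed in \cite[Section 7.4]{DNY}.
\end{remark}

\begin{theorem}\label{thm:main}
There are universal constants $\eta,\gamma\in(0,1)$ with the following property. Let $\Phi\in\IL$ and let $u$ be a minimizer of $\E^\Phi$ in $\Omega$, possibly changing sign. Then $u$ is locally Lipschitz, $\Reg(u)$ is a $C^{1,\gamma}$ hypersurface, and
\[
\Hm^{n-2-\eta}(\Sing(u))=0\quad\text{if }n\ge3,\qquad \Sing(u)=\varnothing\quad\text{if }n=2.
\]
Moreover, if $B_2\subset\Omega$ and $|u|\le M$ in $B_2$, then
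\begin{equation}\label{eq:mink}
\int_{B_1}\dist(x,\Sing(u))^{-2-\eta}\,dx\le C(n,\Lambda,M).
\end{equation}
\end{theorem}

By \eqref{eq:mink}, the $r$-neighborhood of $\Sing(u)$ has volume at most $Cr^{2+\eta}$ in $B_1$. Even for smooth $\Phi$ and $u\ge0$, the theorem adds to \cite{DNY} that $\eta$ is determined by the dimension and the ellipticity alone.

The $L^{2+\eta}$ Hessian estimate of \cite[Theorem 1.7]{DNY} holds on the set where $|\na u|$ is bounded below. We obtain it on the whole positivity set, again without continuity of $D^2\Phi$.

\begin{theorem}\label{thm:hess}
Let $\Phi\in\IL$ with $g(t)=t$, and let $u$ be a minimizer of $\E^\Phi$ in $B_2$ with $0\le u\le M$. Then, for a universal $\eta>0$,
\[
\int_{B_1\cap\{u>0\}}|D^2u|^{2+\eta}\le C(n,\Lambda,M).
\]
\end{theorem}

\begin{remark}
We do not determine the best $\eta$. A singular minimizer in $\R^3$ is announced in \cite{DNY}, so one cannot expect more than $\dim_\Hm\Sing(u)\le n-3$. We have neither proved nor disproved this bound. Corollary~\ref{cor:ss} establishes it for the singular points whose blow-ups are self-similar.
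\end{remark}

The proof has two parts. The first is an $\e$-regularity theorem for minimizers, Theorem~\ref{thm:eps}. We follow the compactness scheme of De Silva \cite{DS}, and we distinguish a degenerate from a nondegenerate negative phase as in \cite{DFS}. Since $D^2\Phi$ is merely bounded, the limit problem is nonlinear, and we do not identify it through viscosity inequalities. We pass to the limit in the domain variation identity and apply De Giorgi's theorem to the result. For a variational linearization of Bernoulli problems, going back to Andersson and Weiss, see \cite{X2}. The Lipschitz bound then follows from a dichotomy in the manner of \cite{DK,DSS}.

The second part is the Hardy inequality
\begin{equation}\label{eq:hardyintro}
\int\frac{\psi^2}{\rho^2}\le C\int|\na\psi|^2 ,
\end{equation}
where $\rho(x)\le\dist(x,\Sing(u))$ measures the scale at which $u$ becomes flat near $x$. Translating $u$ by $t\psi e$ costs at most $Ct^2\int|\na\psi|^2$ in energy, and so does taking the maximum of $u$ and its translate. This comparison is due to Savin and Valdinoci \cite{SV}; see also \cite{CSV}. We show that near a non-flat point there is a ball in $\{u>0\}$ on which some derivative $\partial_eu$ changes sign. In each such ball the maximum has a corner, and smoothing the corner recovers a definite amount of energy. Summing over all locations and scales gives \eqref{eq:hardyintro}. Testing with $\psi\approx\rho^{-\eta/2}$ then gives \eqref{eq:mink}, in the spirit of the results of Koskela and Zhong \cite{KZ} on Hardy inequalities and dimension.

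In contrast with \cite{DNY}, we use no second variation along the free boundary, so no continuity argument in the space of integrands is needed. For hypersurfaces minimizing a parametric integrand, the corresponding singular set estimate is due to Schoen, Simon and Almgren \cite{SSA}. It was extended to $C^{1,1}$ integrands by Figalli \cite{Fi}, by a different method.

Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:reg} contains the regularity and compactness properties of minimizers. The Hardy inequality is proved in Section~\ref{sec:hardy} and the main theorems in Section~\ref{sec:proofs}. Section~\ref{sec:ss} treats self-similar singular points. The proof of $\e$-regularity is given in Appendix~\ref{app:eps}.

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, $c$ and $C$ are positive universal constants, and $\simeq$ means comparability up to such constants. We write $x=(x',x_n)$, $t^\pm=\max\{\pm t,0\}$ and $B_r^\pm=B_r\cap\{\pm x_n>0\}$.

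\subsection{The class of integrands}
The class $\IL$ is compact in $C^1_{\rm loc}(\R^n)$. For $\Phi\in\IL$ we set $G(t):=tg(t)$ and
\[
W_a(p):=\Phi(p)-\Phi(a)-D\Phi(a)\cdot(p-a),\qquad \cG(p):=D\Phi(p)\cdot p-\Phi(p).
\]
The function $G$ is doubling, $G(t)\le t$ for $t\le1$, and $G(t)\ge t$ for $t\ge1$. Integrating \eqref{eq:ell} along segments, as in \cite{DE}, we find for $m=|a|+|p|>0$ that
\begin{equation}\label{eq:W}
W_a(p)\simeq\frac{g(m)}m|p-a|^2,\qquad |DW_a(p)|\le C\frac{g(m)}m|p-a|.
\end{equation}
In particular $\Phi(p)\simeq\cG(p)\simeq G(|p|)$, and
\begin{equation}\label{eq:W2}
G(m)\le C\big(G(|a|)+W_a(p)\big),\qquad |p|\,|DW_a(p)|\le C\Big(W_a(p)+\sqrt{G(|a|)W_a(p)}\Big).
\end{equation}
Since $D\cG(p)=D^2\Phi(p)p$ a.e., we also have
\begin{equation}\label{eq:cG}
|D\cG(p)|\le Cg(|p|),\qquad \tfrac d{dt}\cG(t\nu)\ge c\,g(t)\quad\text{for }|\nu|=1 .
\end{equation}

Suppose that $\theta I\le D^2\Psi\le\theta^{-1}I$ on an open convex set containing $p\ne q$. Put $\xi=q-p$ and $\sigma=D\Psi(q)-D\Psi(p)$. Then
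\begin{equation}\label{eq:secant}
\sigma=A\xi,\qquad A:=I-\frac{\xi\otimes\xi}{|\xi|^2}+\frac{\sigma\otimes\sigma}{\sigma\cdot\xi},
\end{equation}
and $A$ is symmetric and elliptic, with constants depending only on $\theta$. Thus the difference of two solutions of $\divv D\Psi(\na v)=0$ with gradients in that set solves a linear uniformly elliptic equation in divergence form.

\subsection{The functional and its domain variations}
For $\lambda>0$, let $\E_\lambda(u;D):=\int_D\Phi(\na u)+\lambda\chi_{\{u>0\}}$. We omit $D$ when it is clear from the context. A function $u$ of locally finite energy is a \textit{minimizer} in $\Omega$ if $\E_\lambda(u;D)\le\E_\lambda(w;D)$ whenever $D\Subset\Omega$ and $w-u\in W^{1,1}_0(D)$. When $\lambda$ is not mentioned, it equals $1$.

If $u$ minimizes $\E_\lambda$, then so does $u_{x,r}(y):=u(x+ry)/r$. For $M>0$, the function $u/M$ is a minimizer for the integrand $\Phi(M\cdot)/G(M)\in\IL$ and the constant $\lambda/G(M)$.

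\begin{lemma}\label{lem:inner}
Let $u$ minimize $\E_\lambda$, let $|e|=1$, and let $\psi$ be Lipschitz with compact support. For small $|t|$, define $u_t$ by $u_t(x+t\psi(x)e)=u(x)$. Then
\begin{equation}\label{eq:stress}
\divv T_e=0,\qquad T_e:=\partial_eu\,D\Phi(\na u)-\big(\Phi(\na u)+\lambda\chi_{\{u>0\}}\big)e,
\end{equation}
and
\begin{equation}\label{eq:cost}
\E_\lambda(u_t)\le\E_\lambda(u)+Ct^2\int G(|\na u|)|\na\psi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $J=1+t\partial_e\psi$ and $p=\na u(x)$. The gradient of $u_t$ at $x+t\psi(x)e$ is $p_t=p-tJ^{-1}(p\cdot e)\na\psi$. A change of variables gives
\[
\E_\lambda(u_t)-\E_\lambda(u)=-t\int T_e\cdot\na\psi+\int JW_p(p_t),
\]
and $W_p(p_t)\le Ct^2G(|p|)|\na\psi|^2$ by \eqref{eq:W}. The linear term vanishes by minimality.
\end{proof}

\subsection{PDE estimates}
By a \textit{solution} we mean a weak solution of $\divv D\Phi(\na h)=0$ with locally finite energy. Solutions in $B_1$ satisfy, for a universal $\gamma>0$,
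\begin{equation}\label{eq:interior}
\sup_{B_{1/2}}G(|\na h|)\le C\int_{B_1}G(|\na h|),\qquad \|\na h\|_{C^{0,\gamma}(B_{1/2})}\le C\osc_{B_1}h .
\end{equation}
For $\Phi$ and $g$ smooth away from the origin, this is due to Lieberman \cite[Theorem 1.7 and Lemma 5.1]{Li}; see also \cite{An}. The general case follows by approximation. Indeed, averaging $\Phi(Lp)$ over matrices $L$ near the identity, and $g(st)$ over $s$ near $1$, makes both smooth away from the origin and changes $\Lambda$ by a bounded factor.

Let $\cM^\pm$ be the Pucci operators with constants $1/\Lambda$ and $\Lambda$. Let $\cS$ be the class of continuous functions with $\cM^-(D^2h)\le0\le\cM^+(D^2h)$ in the viscosity sense \cite{CC}. A mollification of $D^2\Phi$ is, at each point, a positive multiple of a matrix with eigenvalues in $[1/\Lambda,\Lambda]$. Hence, for $\varphi\in C^2$,
\begin{equation}\label{eq:pucci}
\cM^+(D^2\varphi)\le0\ \Longrightarrow\ \divv D\Phi(\na\varphi)\le0,\qquad
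\cM^-(D^2\varphi)\ge0\ \Longrightarrow\ \divv D\Phi(\na\varphi)\ge0
\end{equation}
in the sense of distributions. By the weak comparison principle, solutions belong to $\cS$. We use the following form of Krylov's boundary estimate.

\begin{lemma}[{\cite[Theorem 1.1]{SS}}]\label{lem:krylov}
Let $h\in\cS$ in $B_1^+$ be continuous up to $\{x_n=0\}$, with $C^{1,\gamma}$ boundary values there for some $\gamma>0$. Then $h(x)=h(0)+q\cdot x+o(|x|)$ in $B_1^+$ for some $q\in\R^n$.
\end{lemma}

\begin{lemma}\label{lem:trans}
Let $\theta I\le D^2\Psi^\pm\le\theta^{-1}I$, and let $v\in H^1(B_1)$ satisfy
\[
\int_{B_1^+}D\Psi^+(\na v)\cdot\na\varphi+\int_{B_1^-}D\Psi^-(\na v)\cdot\na\varphi=0\qquad\text{for all }\varphi\in C_c^\infty(B_1).
\]
Then $v\in C^{1,\gamma}(\overline{B^\pm_{3/4}})$ and $\|D^2v\|_{L^{2+\eta}(B^\pm_{3/4})}\le C\|\na v\|_{L^2(B_1)}$, with $\gamma,\eta,C>0$ depending on $n$ and $\theta$. The same holds in the upper half-ball if $v\in H^1(B_1^+)$ and the second integral is absent. The bounds on $D^2\Psi^\pm$ are needed only on a convex neighborhood of the closure of the range of $\na v$.
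\end{lemma}

\begin{proof}
The second case reduces to the first by even reflection. By \eqref{eq:secant}, tangential difference quotients of $v$ solve linear uniformly elliptic equations across $\{x_n=0\}$. The estimates of Caccioppoli, De Giorgi--Nash \cite[Chapter 8]{GT} and Meyers \cite{Me} therefore bound $\na\partial_jv$ in $L^{2+\eta}_{\rm loc}$ for $j<n$, and they give $\int_{B_s(x)}|\na\partial_jv|^2\le Cs^{n-2+2\gamma}$ locally uniformly in $x$.

In each open half-ball, $v\in H^2_{\rm loc}$. Mollifying $\Psi^\pm$ shows that $A:D^2v=0$ there for some measurable, uniformly elliptic $A$. So $|\partial_{nn}v|\le C\sum_{j<n}|\na\partial_jv|$, and both estimates hold for the full Hessian in each half. Morrey's lemma completes the proof.
\end{proof}

\section{Regularity and compactness for minimizers}\label{sec:reg}

\subsection{Continuity and nondegeneracy}
The next two lemmas are standard; compare \cite{ACF,MW,DK}. We include proofs that cover our class of integrands.

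\begin{lemma}\label{lem:holder}
A minimizer $u$ of $\E_\lambda$ in $B_1$ is continuous, is a solution in $B_1\setminus\Gamma(u)$, and satisfies
\begin{equation}\label{eq:cacc}
\int_{B_{3/4}}G(|\na u^\pm|)\le C\,G\Big(\sup_{B_1}u^\pm\Big).
\end{equation}
If $|u|\le1$ and $\lambda\le1$, then $\|u\|_{C^{0,1/2}(B_{1/2})}\le C$.
\end{lemma}

\begin{proof}
Let $h$ be the solution in $B_r(x)\Subset B_1$ with the boundary values of $u$. By minimality,
\begin{equation}\label{eq:repl}
\int_{B_r(x)}W_{\na h}(\na u)=\int_{B_r(x)}\Phi(\na u)-\Phi(\na h)\le\lambda|B_r| .
\end{equation}
By \eqref{eq:W2} and \eqref{eq:interior}, the quantity $I(s)=\int_{B_s(x)}G(|\na u|)$ satisfies $I(s)\le C(s/r)^nI(r)+C\lambda r^n$ for $s\le r$. The usual iteration gives $I(s)\le C(s/r)^{n-1/2}(I(r)+\lambda r^n)$. Since $t\le1+G(t)$, Morrey's lemma bounds $u$ in $C^{0,1/2}_{\rm loc}$ in terms of $\lambda$ and the energy.

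If $u>0$ in $B_r(x)$, or if $u\le0$ in $B_r(x)$, then replacing $u$ by $h$ does not increase the volume term. So $u=h$ in these cases. Testing the equation with $\zeta^{1+\Lambda}u^\pm$, for a cutoff $\zeta$, gives \eqref{eq:cacc}. The last assertion follows.
\end{proof}

In particular, $\cM^+(D^2u^\pm)\ge0$ in the viscosity sense.

\begin{lemma}\label{lem:nondeg}
There is a universal $c_0>0$ such that, if $u$ is a minimizer in $B_r(x)$ and $u\le c_0r$ there, then $u\le0$ in $B_{r/4}(x)$.
\end{lemma}

\begin{proof}
Assume $B_r(x)=B_1$ and $c_0\le1$. Put $r_j=\frac14+2^{-j-1}$, $M_j=\sup_{B_{r_j}}u^+$ and $m_j=|\{u>0\}\cap B_{r_j}|$. Let $\zeta\ge0$ vanish in $B_{r_{j+1}}$ and equal $1$ on $\partial B_{r_j}$, with $|\na\zeta|\le C2^j$. Comparison with $\min\{u,M_j\zeta\}$ in $B_{r_j}$ gives
\[
m_{j+1}\le C\,G(C2^jM_j)\,m_j\le C^{j+1}M_jm_j .
\]
The local maximum principle \cite[Theorem 4.8]{CC} gives $M_{j+1}\le C^{j+1}M_jm_j$. So $y_j=M_jm_j$ satisfies $y_{j+1}\le C^{2j+2}y_j^2$, and $y_j\to0$ if $c_0$ is small. Hence $u^+=0$ in $B_{1/4}$.
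\end{proof}

\subsection{Epsilon regularity}
Let $P_{\alpha,\beta}(t):=\alpha t^+-\beta t^-$. For a unit vector $\nu$ and $\alpha>0$, $\beta\ge0$, the function $P_{\alpha,\beta}(x\cdot\nu)$ satisfies \eqref{eq:stress} with $e=\nu$ exactly when
\begin{equation}\label{eq:bern}
\cG(\alpha\nu)-\cG(\beta\nu)=\lambda .
\end{equation}
By \eqref{eq:cG}, each pair $(\beta,\nu)$ determines a unique such $\alpha$, and $\alpha>\beta$.

\begin{definition}\label{def:flat}
A minimizer $u$ of $\E_\lambda$ is \textit{$\e$-flat in $B_1$} if $0\in\Gamma(u)$ and, for some $(\alpha,\beta,\nu)$ satisfying \eqref{eq:bern},
\begin{equation}\label{eq:flat}
\alpha(x\cdot\nu-\e)^+\le u^+\le\alpha(x\cdot\nu+\e)^+,\qquad |u^--\beta(x\cdot\nu)^-|\le\beta\e+\alpha\e^4\qquad\text{in }B_1 .
\end{equation}
It is \textit{$\e$-flat in $B_r(x)$} if $u_{x,r}$ is $\e$-flat in $B_1$.
\end{definition}

For $u\ge0$ and $\beta=0$ this is the usual one-phase flatness. The definition is invariant under $u\mapsto u/M$.

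\begin{theorem}[$\e$-regularity]\label{thm:eps}
There are universal $\eb,\gamma>0$ such that the following holds for all $\Phi\in\IL$ and $\lambda>0$. If a minimizer $u$ of $\E_\lambda$ is $\eb$-flat in $B_1$, then $\{u>0\}\cap B_{1/2}$ is a $C^{1,\gamma}$ epigraph in the direction $\nu$. Moreover,
\[
|\na u|\le C\alpha\ \text{ in }B_{1/2},\qquad |\na u-\alpha\nu|\le\alpha/4\ \text{ in }\{u>0\}\cap B_{1/2}.
\]
\end{theorem}

The proof, in Appendix~\ref{app:eps}, uses only Section~\ref{sec:prelim} and Lemma~\ref{lem:holder}.

\subsection{The Lipschitz estimate}
The second assertion below is what makes $\eta$ independent of the size of $u$.

\begin{proposition}\label{prop:lip}
Let $u$ be a minimizer in $B_1$ with $|u|\le M$. Then $|\na u|\le C(1+M)$ in $B_{1/2}$. There are also a universal $L_0$ and a radius $r_M=r_M(n,\Lambda,M)\in(0,\frac12]$ such that, if $0\in\Gamma(u)$, then either $u$ is $\eb$-flat in $B_r$ for some $r\in[r_M,1]$, or $|\na u|\le L_0$ in $B_{r_M}$.
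\end{proposition}

\begin{proof}
\textit{Step 1: A dichotomy.} We find universal $M_*$ and $r_1$ such that, if $0\in\Gamma(u)$ and $M\ge M_*$, then either $|u|\le r_1M/2$ in $B_{r_1}$, or $u$ is $\eb$-flat in $B_{r_1}$ with $\alpha\le CM$.

The function $\tilde u=u/M$ is a minimizer with constant $\lambda\le1/M_*$. Let $h$ be the solution in $B_{3/4}$ with the same boundary values. By \eqref{eq:cacc}, both functions have bounded energy in $B_{3/4}$. By \eqref{eq:W}, for every $\delta>0$,
\[
|p-a|\le\delta(1+|a|+|p|)+C_\delta W_a(p).
\]
So \eqref{eq:repl} shows that $\|\tilde u-h\|_{L^1(B_{3/4})}$ is as small as we wish when $M_*$ is large. Both functions are uniformly H\"older continuous in $B_{1/2}$, so they are uniformly close there. Using \eqref{eq:interior}, we choose first $r_1$ and then $M_*$ so that
\[
|\tilde u-\xi\cdot x|\le\eb r_1/8\quad\text{in }B_{r_1},\qquad\text{where }\xi=\na h(0),\ |\xi|\le C .
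\]
If $|\xi|\le1/4$, the first alternative holds. Otherwise write $\xi=\beta\nu$ with $|\nu|=1$. The solution of \eqref{eq:bern} satisfies $0<\alpha-\beta\le C\lambda$, so the second alternative holds if $M_*$ is large.

\textit{Step 2: Iteration.} Let $0\in\Gamma(u)$ and $M_j=\max\{2^{-j}M,M_*\}$. By Step 1, we have $|u|\le M_jr_1^j$ in $B_{r_1^j}$ until the second alternative occurs. If it occurs, Theorem~\ref{thm:eps} controls all smaller scales. In either case $|u(x)|\le C(1+M)|x|$. Apply this at every point of $\Gamma(u)\cap B_{3/4}$ and use \eqref{eq:interior} in balls that do not meet $\Gamma(u)$. This gives the gradient bound.

Finally, let $j$ be the first index with $M_j=M_*$, and put $r_M=r_1^j/2$. If the second alternative has not occurred in the first $j$ steps, we apply the gradient bound to $u_{0,r_1^j}$, which is bounded by $M_*$.
\end{proof}

By Lemma~\ref{lem:nondeg} and Proposition~\ref{prop:lip}, each small ball centered on $\Gamma(u)$ contains a ball of comparable radius in $\{u>0\}$. Hence $|\Gamma(u)|=0$.

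\subsection{Compactness}

\begin{lemma}\label{lem:compact}
Let $\Phi_k\to\Phi$ in $\IL$, and let $u_k$ minimize $\E^{\Phi_k}$ in $B_1$, with $0\in\Gamma(u_k)$. Suppose that the $u_k$ are uniformly Lipschitz and converge uniformly to $u$. Then:
\begin{enumerate}
\item $0\in\Gamma(u)$, and $u$ minimizes $\E^\Phi$ among Lipschitz competitors. If $\Phi_k=\Phi$ for all $k$, then $u$ is a minimizer.
\item If $0\in\Reg(u)$, there is $r>0$ such that $u_k$ is $\eb$-flat in $B_r$ for all large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lemma~\ref{lem:nondeg} gives $\sup_{B_r}u\ge c_0r$ for $r<1$, so $0\in\Gamma(u)$. Let $w$ be a competitor in $B_s$, and let $s<s'<1$. Take a cutoff $\zeta\in C_c^\infty(B_{s'})$ equal to $1$ in $B_s$, and compare $u_k$ with $w+(1-\zeta)(u_k-u)$. Lower semicontinuity gives $\E^\Phi(u;B_s)\le\E^\Phi(w;B_s)+C'|B_{s'}\setminus B_s|$, where $C'$ depends on the Lipschitz bound. Let $s'\downarrow s$.

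(2) Let $\nu$ be the inner normal at $0$, and let $w$ be a blow-up of $u$ at $0$. Then $\pm w\ge0$ in $\{\pm x\cdot\nu>0\}$. By Lemma~\ref{lem:nondeg}, on any compact subset of the interior of $\{u\le0\}$ we have $u_k\le0$ for large $k$. So $u$ is a solution off $\Gamma(u)$, and $w$ is a solution in both half-spaces.

By Lemma~\ref{lem:krylov}, $w=P+o(|x|)$, where $P=P_{\alpha,\beta}(x\cdot\nu)$ and $\alpha,\beta\ge0$. Thus $P$ is itself a blow-up of $u$, and a limit of rescalings of the $u_k$. By (1), $\alpha>0$ and $P$ satisfies \eqref{eq:stress}, hence \eqref{eq:bern}. Let $\alpha_k\to\alpha$ solve \eqref{eq:bern} for $\Phi_k$ and $(\beta,\nu)$.

Given $\delta>0$, choose $r$ with $|u-P|\le\delta r$ in $B_{2r}$. Then $|u_k-P|\le2\delta r$ there for large $k$. If $\delta$ is small, Lemma~\ref{lem:nondeg} gives $u_k\le0$ in $B_r\cap\{x\cdot\nu\le-\eb r/2\}$. These two facts imply \eqref{eq:flat} for $(u_k)_{0,r}$ and $(\alpha_k,\beta,\nu)$, with $\e=\eb$, provided $\delta$ is small enough.
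\end{proof}

Applying (2) to a constant sequence, we see that a free boundary point is regular if and only if $u$ is $\eb$-flat in some ball centered at it. In particular, $\Reg(u)$ is of class $C^{1,\gamma}$.

\section{A Hardy inequality for the flatness scale}\label{sec:hardy}

For a minimizer $u$ in $\Omega$ with $\Gamma(u)\ne\varnothing$ and for $z\in\Gamma(u)$, set
\[
r(z):=\sup\{r:\ B_r(z)\subset\Omega,\ u\text{ is $\eb$-flat in }B_r(z)\},\qquad \rho(x):=\inf_{z\in\Gamma(u)}\big(|x-z|+r(z)\big),
\]
with $\sup\varnothing=0$. The function $\rho$ is $1$-Lipschitz, and
\begin{equation}\label{eq:rho}
\dist(x,\Gamma(u))\le\rho(x)\le\dist(x,\Sing(u)).
\end{equation}
In particular, $\rho>0$ a.e.\ in $\Omega$. Throughout this section we assume that
\begin{equation}\label{eq:standing}
B_4\subset\Omega\qquad\text{and}\qquad|\na u|\le L_0\ \text{ in }B_4 .
\end{equation}

\begin{proposition}\label{prop:hardy}
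For every Lipschitz function $\psi$ with compact support in $B_2$,
\[
\int\frac{\psi^2}{\rho^2}\le C\int|\na\psi|^2 .
\]
\end{proposition}

\subsection{Balls on which the gradient turns}
Given $\sigma\in(0,1)$ and a unit vector $e$, we call $B_s(y)$ a \textit{turning ball in the direction $e$} if:
\begin{enumerate}
\item[(a)] $B_{8s}(y)\subset\{u>0\}$ and $\dist(y,\Gamma(u))\le s/\sigma$;
\item[(b)] $|\na u-\na u(y)|\le|\na u(y)|/4$ in $B_{3s}(y)$;
\item[(c)] $B_{s/2}(y)$ contains two balls of radius $\sigma s$, with $\partial_eu\ge\sigma$ on one and $\partial_eu\le-\sigma$ on the other.
\end{enumerate}

\begin{lemma}\label{lem:turn}
There are a universal $\sigma\in(0,1)$ and a universal finite set $\mathcal N\subset\mathbb S^{n-1}$ with the following property. If $z\in\Gamma(u)$, $B_R(z)\subset B_4$ and $r(z)<\sigma R$, then there is a turning ball $B_s(y)$, in a direction $e\in\mathcal N$, with $s\ge\sigma R$ and $B_{8s}(y)\subset B_R(z)$.
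\end{lemma}

\begin{proof}
Let $\mathcal N_k$ be increasing finite sets with dense union in $\mathbb S^{n-1}$. Suppose that the statement fails for $\sigma=1/k$ and $\mathcal N_k$, for every $k$. Rescale the counterexamples $u_k$ so that $B_R(z)=B_1$. A subsequence converges to some $u$ as in Lemma~\ref{lem:compact}. By \eqref{eq:interior}, the convergence is $C^1_{\rm loc}$ in $U:=\{u>0\}\cap B_1$.

Let $y\in U$ with $\na u(y)\ne0$. Choose $s$ with $B_{8s}(y)\Subset U$ and $|\na u-\na u(y)|\le|\na u(y)|/8$ in $B_{3s}(y)$. If $\na u$ took two non-parallel values in $B_{s/4}(y)$, then $\partial_eu$ would take both signs there for some $e\in\bigcup_k\mathcal N_k$. Then $B_s(y)$ would be a turning ball of $u_k$ for large $k$, which is excluded. So $u$ is a function of one variable near $y$, and the equation forces it to be affine near $y$.

It follows that $u$ agrees with an affine function $\ell$ on each component $V$ of $U$. Since $u(0)=0$, the set $\partial V\cap B_1$ is nonempty, and $\ell$ vanishes on it. Hence $V=\{\ell>0\}\cap B_1$ is a spherical cap. These caps are disjoint, so only finitely many of them meet $B_{1/2}$. As $0\in\Gamma(u)$, one or two of them are half-balls.

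If there are two, then $u>0$ a.e.\ in $B_1$. So $u$ minimizes $\int\Phi(\na u)$ among Lipschitz competitors and is a solution in $B_1$. This is impossible, because $u$ is not $C^1$. If there is only one, then $0\in\Reg(u)$. In that case Lemma~\ref{lem:compact}(2) contradicts $r(0)<1/k$.
\end{proof}

From now on, $\sigma$ is the constant of Lemma~\ref{lem:turn}.

\begin{lemma}\label{lem:gain}
Let $B_{s_i}(y_i)$ be finitely many turning balls in the same direction $e$, such that the balls $B_{4s_i}(y_i)\subset B_3$ are disjoint. Let $\psi$ be Lipschitz, supported in $\overline{B_3}$, and equal to a constant $\psi_i$ on each $B_{3s_i}(y_i)$. Then
\[
\sum_i\psi_i^2s_i^{n-2}\le C\int|\na\psi|^2 .
\]
\end{lemma}

\begin{proof}
Let $t>0$ be small, let $u_t$ be as in Lemma~\ref{lem:inner}, and set $w=\max\{u,u_t\}$. We have
\[
\E^\Phi(w)+\E^\Phi(\min\{u,u_t\})=\E^\Phi(u)+\E^\Phi(u_t).
\]
By minimality and \eqref{eq:cost},
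\begin{equation}\label{eq:max}
\E^\Phi(w)\le\E^\Phi(u)+Ct^2\int|\na\psi|^2 .
\end{equation}
We claim that a modification of $w$ inside $B_{2s_i}(y_i)$ lowers its energy by $ct^2\psi_i^2s_i^{n-2}$. After all these modifications the energy is still at least $\E^\Phi(u)$, so the claim and \eqref{eq:max} prove the lemma.

Fix $i$ with $\psi_i\ne0$. Write $s=s_i$ and $m=t|\psi_i|$, and center all balls at $y_i$. Let $p_0=\na u(y_i)$. By (b) and (c), $|p_0|\simeq1$, so $D^2\Phi\simeq I$ on $\{|p-p_0|<|p_0|/2\}$. In $B_{2s}$, the function $u_t=u(\cdot-t\psi_ie)$ is a positive solution. By (b) and \eqref{eq:secant}, the difference $f=u_t-u$ satisfies
\[
\divv(A\na f)=0,\qquad D\Phi(\na w)-D\Phi(\na u)=A\na f^+\qquad\text{in }B_{2s},
\]
with $A$ symmetric and uniformly elliptic. By (c), $B_{s/2}$ contains a ball of radius $\sigma s/2$ on which $f\ge\sigma m$, and another on which $f<0$.

Let $h$ solve $\divv(A\na h)=0$ in $B_s$ with the boundary values of $f^+$. Since $f^+$ is a subsolution, $h\ge f^+$. The Harnack inequality then gives $h\ge cm$ in $B_{s/2}$, so that $\int_{B_s}(h-f^+)\ge cms^n$.

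Let $\phi\in H_0^1(B_s)$ solve $-\divv(A\na\phi)=1$, so that $0\le\phi\le Cs^2$. Take $0\le\zeta\in C_c^\infty(B_{2s})$ equal to $1$ in $B_s$, with $|\na\zeta|\le2/s$. Testing the subsolution $f^+$ with $Cs^2\zeta-\phi\ge0$, we obtain
\[
cms^n\le\int_{B_s}(h-f^+)=-\int A\na f^+\cdot\na\phi\le-Cs^2\int A\na f^+\cdot\na\zeta=-Cs^2\int D\Phi(\na w)\cdot\na\zeta .
\]
Adding $\tau m\zeta$ to $w$, with $\tau\in(0,1)$, does not change the positivity set. For small $t$ we therefore have
\[
\E^\Phi(w+\tau m\zeta)-\E^\Phi(w)\le(-c\tau+C\tau^2)\,m^2s^{n-2}.
\]
A small universal $\tau$ gives the claim.
\end{proof}

\subsection{Proof of the Hardy inequality}

\begin{proof}[Proof of Proposition~\ref{prop:hardy}]
On $\{\rho\ge\sigma/4\}$ we use the Poincar\'e inequality. Let $Y=B_2\cap\{0<\rho<\sigma/4\}$. For $x\in Y$, choose $z\in\Gamma(u)$ with $|x-z|+r(z)<2\rho(x)$, and apply Lemma~\ref{lem:turn} with $R=2\rho(x)/\sigma$. This gives a turning ball $B_s(y)$ with
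\[
s\simeq\rho(x),\qquad|x-y|\le Cs,\qquad B_{8s}(y)\subset B_3 .
\]
By Vitali's lemma, the balls $B_{4s}(y)$ have a countable disjoint subfamily $\{B_{4s_i}(y_i)\}$ whose union meets each of them. By (a), two such balls that intersect have comparable radii. Hence $Y$ is covered by the sets
\[
Y_i=\{x\in B_{Cs_i}(y_i):\ \rho(x)\ge s_i/C\}.
\]

Let $\psi_i$ be the mean of $\psi$ over $B_{4s_i}(y_i)$. Let $\zeta_i\in C_c^\infty(B_{4s_i}(y_i))$ be a cutoff equal to $1$ on $B_{3s_i}(y_i)$, with $|\na\zeta_i|\le C/s_i$. Take any finite subfamily with a common direction, and let $\tilde\psi=\psi+\sum\zeta_i(\psi_i-\psi)$, the sum being over this subfamily. The Poincar\'e inequality gives $\int|\na\tilde\psi|^2\le C\int|\na\psi|^2$. We apply Lemma~\ref{lem:gain} to $\tilde\psi$ and sum over the directions in $\mathcal N$ to get
\[
\sum_i\psi_i^2s_i^{n-2}\le C\int|\na\psi|^2 .
\]
On $Y_i$ we have $|\psi-\psi_i|\le Cs_i\,\mathsf M|\na\psi|$, where $\mathsf M$ is the Hardy--Littlewood maximal operator. Therefore
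\[
\int_Y\frac{\psi^2}{\rho^2}\le C\sum_i\psi_i^2s_i^{n-2}+C\int(\mathsf M|\na\psi|)^2\le C\int|\na\psi|^2 .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:rho}
Under \eqref{eq:standing}, we have $\int_{B_1}\rho^{-2-\eta}\le C$ for a universal $\eta\in(0,1)$.
\end{corollary}

\begin{proof}
Proposition~\ref{prop:hardy} gives $\int_{B_{3/2}}\rho^{-2}\le C$. Let $\zeta\in C_c^\infty(B_{3/2})$ equal $1$ in $B_1$. Apply the proposition to $\psi=\zeta\max\{\rho,\delta\}^{-\eta/2}$, where $\delta>0$. Since $|\na\rho|\le1$,
\[
\int_{\{\rho>\delta\}}\zeta^2\rho^{-2-\eta}\le C\eta^2\int_{\{\rho>\delta\}}\zeta^2\rho^{-2-\eta}+C\int_{B_{3/2}}\rho^{-\eta}.
\]
For small $\eta$, the first term on the right is absorbed. The second is bounded because $\rho^{-\eta}\le1+\rho^{-2}$. Let $\delta\to0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
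The Lipschitz bound and the regularity of $\Reg(u)$ were shown in Section~\ref{sec:reg}. Let $B_2\subset\Omega$ and $|u|\le M$ in $B_2$. We may assume $\Gamma(u)\neq\varnothing$. Put $r_*=r_{2M}/12$, with $r_{2M}$ from Proposition~\ref{prop:lip}, and take $x\in B_{5/4}$.

If $\rho(x)\ge2r_*$, then $\rho\ge r_*$ in $B_{r_*}(x)$. Otherwise there is $z\in\Gamma(u)$ with $|x-z|+r(z)<2r_*$. Then the first alternative of Proposition~\ref{prop:lip} fails for $u_{z,1/2}$, so $|\na u|\le L_0$ in $B_{6r_*}(z)\supset B_{4r_*}(x)$. Thus Corollary~\ref{cor:rho} applies to $u_{x,r_*}$. In both cases $\int_{B_{r_*}(x)}\rho^{-2-\eta}\le Cr_*^{n-2-\eta}$. A covering gives
\begin{equation}\label{eq:rhoint}
\int_{B_{5/4}}\rho^{-2-\eta}\le C(n,\Lambda,M),
\end{equation}
and \eqref{eq:mink} follows from \eqref{eq:rho}.

If $n=2$, the function $|x-z|^{-2-\eta}$ is not integrable near $z$, so there are no singular points. Let $n\ge3$. By \eqref{eq:mink}, the $r$-neighborhood of $\Sing(u)\cap B_{1/2}$ has volume $o(r^{2+\eta})$. So this set is covered by $o(r^{2+\eta-n})$ balls of radius $r$, and it is $\Hm^{n-2-\eta}$-null. Rescaling and a countable covering of $\Omega$ complete the proof.
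\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hess}]
Here $C$ may depend on $M$. We decrease $\eta$ so that Lemma~\ref{lem:trans} applies with the universal ellipticity constants that occur below. For $x\in B_1\cap\{u>0\}$, let $d=\min\{\rho(x),1\}/100$, where $\rho=\infty$ if $\Gamma(u)=\varnothing$. We claim that
\begin{equation}\label{eq:localhess}
\int_{B_d(x)\cap\{u>0\}}|D^2u|^{2+\eta}\le Cd^{\,n-2-\eta}.
\end{equation}
Since $\min\{\rho,1\}\simeq d$ on $B_d(x)$, the theorem follows from \eqref{eq:localhess}, \eqref{eq:rhoint} and Vitali's lemma.

If $B_{2d}(x)\subset\{u>0\}$, we use the Lipschitz bound and Lemma~\ref{lem:trans} with $\Psi^\pm=\Phi$. Otherwise there is $z\in\Gamma(u)\cap B_{2d}(x)$, and $r(z)\ge98d$. So the conclusions of Theorem~\ref{thm:eps} hold in $B_{45d}(z)$, with $\alpha\le C$. After a rigid motion and division by $\alpha$, we may assume $z=0$, $\nu=e_n$ and $\alpha=1$.

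The partial hodograph map $x\mapsto y=(x',u(x))$ is bi-Lipschitz on $\{u>0\}\cap B_{45d}$. Its image contains $B^+_{12d}$, and it maps $\{u>0\}\cap B_{3d}$ into $B^+_{6d}$. Write its inverse as $x_n=w(y)$. Then $\na u=\pi(\na w)$, where $\pi(q)=(-q',1)/q_n$, and $|\na w-e_n|\le1/3$. The energy becomes $\int F(\na w)\,dy$, where
\[
F(q)=q_n\big(\Phi(\pi(q))+\lambda\big),\qquad D^2F(q)[\xi,\xi]=q_nD^2\Phi(\pi(q))[D\pi(q)\xi,D\pi(q)\xi].
\]
Hence $D^2F\simeq I$ in $B_{1/2}(e_n)$, with universal constants.

For $\varphi\in C_c^\infty(B_{12d})$ and small $|t|$, the function $w+t\varphi$ is the hodograph transform of a competitor for $u$. So $\int_{B^+_{12d}}DF(\na w)\cdot\na\varphi=0$. Lemma~\ref{lem:trans} gives $\int_{B^+_{6d}}|D^2w|^{2+\eta}\le Cd^{\,n-2-\eta}$. Changing variables back yields \eqref{eq:localhess}.
\end{proof}

\section{Self-similar singular points}\label{sec:ss}

Call $x\in\Sing(u)$ \textit{self-similar} if there is $t\in(0,1)$ such that every blow-up $w$ of $u$ at $x$ satisfies $w(t\,\cdot)=tw$. This includes all singular points with only homogeneous blow-ups. A variant of Federer's dimension reduction shows that these points cannot violate the bound $n-3$.

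\begin{corollary}\label{cor:ss}
Let $n\ge3$, let $\Phi\in\IL$, and let $u$ be a minimizer of $\E^\Phi$. The self-similar singular points of $u$ form a set of Hausdorff dimension at most $n-3$.
\end{corollary}

\begin{proof}
Fix compact sets $K\subset\Omega$ and $J\subset(0,1)$, and let $H(x,r)=\min_{t\in J}\|u_{x,r}-u_{x,tr}\|_{L^\infty(B_1)}$. It suffices to treat the set $S$ of points $x\in\Sing(u)\cap K$ with $H(x,r)\to0$ as $r\to0$.

We claim that for each $\tau\in(0,1)$ there is $\delta>0$ such that, for $x\in S$ and $r<\delta^2$, the set
\[
\{y\in S\cap B_r(x):\ H(y,r/\delta)\le\delta^2\}
\]
lies within distance $\tau r$ of an affine $(n-3)$-plane. If not, we let $\delta\to0$ and pass to a limit $w$ of the functions $u_{x,r}$. By Lemma~\ref{lem:compact} and Theorem~\ref{thm:eps}, $w$ is a minimizer in every ball and has affinely independent singular points $y_0,\dots,y_{n-2}$. Moreover $w\circ D_i=t_iw$, where $D_i$ is the dilation with center $y_i$ and some ratio $t_i\in J$.

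The commutator of $D_0$ and $D_i$ is a translation by a nonzero multiple of $y_i-y_0$, and it preserves $w$. Conjugating it by powers of $D_0$ gives arbitrarily short translations in the same direction. So $w$ is invariant along the $(n-2)$-plane through the $y_i$, and this plane lies in $\Sing(w)$. This contradicts Theorem~\ref{thm:main} and proves the claim.

Now $S$ is the union of the sets $S_j=\{y\in S: H(y,s)\le\delta^2\text{ for all }s\le1/j\}$. For small $r$ and $x\in S_j$, the set $S_j\cap B_r(x)$ is covered by $C\tau^{3-n}$ balls of radius $\tau r$ centered on $S_j$. Iterating gives $\dim_\Hm S_j\le n-3+\log C/\log(1/\tau)$. The same bound holds for $S$, and we let $\tau\to0$.
\end{proof}

\appendix

\section{Proof of $\e$-regularity}\label{app:eps}

Given vector fields $a_+$ and $a_-$, set $W[w]:=W_{a_+}(\na w)$ on $\{w>0\}$ and $W[w]:=W_{a_-}(\na w)$ on $\{w\le0\}$. Almost everywhere,
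\begin{equation}\label{eq:identity}
\begin{split}
\Phi(\na w)+\lambda\chi_{\{w>0\}}={}&W[w]+D\Phi(a_+)\cdot\na w^+-D\Phi(a_-)\cdot\na w^-\\
&+\big(\lambda-\cG(a_+)+\cG(a_-)\big)\chi_{\{w>0\}}-\cG(a_-).
\end{split}
\end{equation}
This identity gives a comparison principle directly from minimality.

\begin{lemma}\label{lem:comp}
Let $u$ minimize $\E_\lambda$ in $\Omega$, and let $D\Subset\Omega$ be open. Let $d\in C^2(\overline D)$ with $\na d\ne0$, and let $\varphi=P_{\alpha,\beta}(d)$ with $\alpha>0$, $\beta\ge0$. If
\[
\cM^+(D^2d)\le0\quad\text{and}\quad\cG(\alpha\na d)-\cG(\beta\na d)<\lambda\quad\text{in }D,\qquad u\le\varphi\ \text{ on }\partial D,
\]
then $u\le\varphi$ in $D$. The same holds with these four inequalities reversed and $\cM^-$ in place of $\cM^+$.
\end{lemma}

\begin{proof}
Take $a_+=\alpha\na d$ and $a_-=\beta\na d$, so that $W[\varphi]=0$ a.e. Let $w=\min\{u,\varphi\}$. By minimality and \eqref{eq:identity},
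\[
\begin{split}
0\ge\int_{\{u>\varphi\}}W[u]&+\int_DD\Phi(a_+)\cdot\na(u^+-w^+)+\int_DD\Phi(a_-)\cdot\na(w^--u^-)\\
&+\int_{\{u>0\ge\varphi\}}\big(\lambda-\cG(a_+)+\cG(a_-)\big).
\end{split}
\]
The second and third integrals are nonnegative by \eqref{eq:pucci}. So $\{u>0\ge\varphi\}$ is null, and $W[u]=0$ a.e.\ on $\{u>\varphi\}$. Thus $\na u=\na\varphi$ a.e.\ on $\{u>\varphi\}$, and $(u-\varphi)^+=0$. For the reversed statement, use $w=\max\{u,\varphi\}$.
\end{proof}

In the next statement the new radius may depend on $u$. Because of this, we need no estimates that are uniform over the possible limit problems.

\begin{proposition}[Improvement of flatness]\label{prop:iof}
There are universal $\e_0,r_0>0$ such that, if a minimizer of $\E_\lambda$ is $\e$-flat in $B_1$ with $\e\le\e_0$, then it is $\e/2$-flat in $B_r$ for some $r\in[r_0,1/2]$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $\Phi_k\in\IL$, $\lambda_k>0$, $\e_k\to0$, and minimizers $u_k$ that are $\e_k$-flat in $B_1$ but not $\e_k/2$-flat in $B_r$ for any $r\in[1/k,1/2]$. We normalize $\alpha_k=1$ and $\nu_k=e_n$. We pass to subsequences freely and usually drop the index $k$. In this proof, constants may depend on the sequence but not on $k$. Put
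\[
\kappa=\beta\e+\e^4,\qquad \bar\beta=\lim\beta\in[0,1],\qquad\mu=\lim\beta\e/\kappa\in[0,1].
\]
If $\bar\beta>0$, then $\mu=1$. If $\mu=0$, then $\beta=o(\e^3)$. Define
\[
\underline P=\overline P=P_{1,\beta}\quad\text{if }\mu>0,\qquad\underline P=P_{1,\e^3},\ \ \overline P=P_{1,0}\quad\text{if }\mu=0 .
\]
In both cases, \eqref{eq:flat} gives a constant $K$ such that
\begin{equation}\label{eq:sandwich}
\underline P(x_n-K\e)\le u\le\overline P(x_n+K\e)\qquad\text{in }B_1 .
\end{equation}

\textit{Step 1: The energy excess.} Take $a_+=e_n$ and $a_-=\beta e_n$. We claim that
\begin{equation}\label{eq:excess}
\int_{B_{3/4}}W[u]\le C\e^2 .
\end{equation}
By \eqref{eq:identity} and \eqref{eq:bern}, $u$ minimizes $\int W[\,\cdot\,]$. Let $\zeta$ be smooth, with $0\le\zeta\le K$, $\zeta=0$ in $B_{3/4}$ and $\zeta=K$ outside $B_{7/8}$. Set
\[
\underline w=\underline P(x_n-\e\zeta),\qquad\overline w=\overline P(x_n+\e\zeta),\qquad Z=\{\underline w<u<\overline w\}.
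\]
By \eqref{eq:W}, $W[\underline w]+W[\overline w]\le C\e^2$ pointwise. By \eqref{eq:sandwich}, the function $\min\{\max\{u,\underline w\},\overline w\}$ is a competitor in $B_{7/8}$. It equals $u$ on $Z$, and it equals $\underline w$ or $\overline w$ elsewhere. Hence $\int_{B_{7/8}\setminus Z}W[u]\le C\e^2$.

If $\mu>0$, then $Z\cap B_{3/4}$ is empty. If $\mu=0$, then $u<0$ on $Z\cap B_{3/4}$, and $u^-\le C\e^3$ in $B_1$. In this case \eqref{eq:cacc} gives $\int_{Z\cap B_{3/4}}W[u]\le CG(C\e^3)\le C\e^3$. This proves \eqref{eq:excess}.

\textit{Step 2: The limit problem.} The functions
\[
v_k=\frac{u-x_n}\e\ \text{ in }B_1\cap\{x_n>\e\},\qquad z_k=\frac{u-\beta x_n}\kappa\ \text{ in }B_1\cap\{x_n<-\e\}
\]
belong to $\cS$ and are bounded by $1$. By the Krylov--Safonov estimate, they converge locally uniformly to functions $v\in\cS$ in $B_1^+$ and $z\in\cS$ in $B_1^-$. Let
\[
\Psi_k^+(q)=\e^{-2}W_{e_n}(e_n+\e q),\qquad\Psi_k^-(q)=\e^{-2}W_{\beta e_n}(\beta e_n+\beta\e q).
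\]
For $|q|<1/(2\e)$ we have $D^2\Psi_k^+\simeq I$ and $D^2\Psi_k^-\simeq G(\beta)I$. So $\Psi_k^\pm\to\Psi^\pm$ in $C^1_{\rm loc}$. The limit $\Psi^+$ is uniformly convex and $C^{1,1}$. The same is true of $\Psi^-$ if $\bar\beta>0$, while $\Psi^-=0$ if $\bar\beta=0$.

By \eqref{eq:interior}, $\na u\to e_n$ locally uniformly in $B_1^+$. On compact subsets, $v_k$ therefore solves the uniformly elliptic equation $\divv D\Psi_k^+(\na v_k)=0$. The estimates of Caccioppoli and De Giorgi--Nash give $v_k\to v$ in $C^1_{\rm loc}(B_1^+)$. By \eqref{eq:excess} and Fatou's lemma, $v\in H^1(B^+_{3/4})$.

If $\bar\beta>0$, the same statements hold for $z$ in the lower half-ball. In that case $v$ and $z$ also have the same trace. Indeed, $\hat v_k=(P_{1,\beta}^{-1}(u)-x_n)/\e$ is bounded, and it converges to $v$ and $z$ in the two half-balls. By \eqref{eq:W}, $|\na\hat v_k|\le C\e^{-1}(\sqrt{W[u]}+W[u])$. So \eqref{eq:excess} gives
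\[
\int_{B_{3/4}\cap\{|x_n|<\tau\}}|\na\hat v_k|\le C(\sqrt\tau+\e)\qquad\text{for all }\tau>0,
\]
and the limit has no jump across $\{x_n=0\}$.

Now consider the vector field
\[
T_k=\e^{-1}\big(\partial_nu\,DW_{a_\pm}(\na u)-W[u]e_n\big),
\]
where we use $a_+$ on $\{u>0\}$ and $a_-$ on $\{u\le0\}$. The field $\e T_k$ differs from $T_{e_n}$ in \eqref{eq:stress} by a constant and by terms of the form $\partial_nu^\pm\,\xi-(\xi\cdot\na u^\pm)e_n$, with $\xi$ constant. These are divergence free, so $\divv T_k=0$.

By \eqref{eq:W2} and \eqref{eq:excess},
\[
\int_{B_{3/4}\cap\{|x_n|<\tau\}}|T_k|\le C(\sqrt\tau+\e),\qquad\int_{B_{3/4}\cap\{u\le0\}}|T_k|\le C\big(\sqrt{G(\beta)}+\e\big).
\]
Hence $T_k$ converges in $L^1$ to $D\Psi^+(\na v)$ in $B^+_{3/4}$. In $B_{3/4}^-$ it converges to $D\Psi^-(\na z)$ if $\bar\beta>0$, and to $0$ if $\bar\beta=0$. In either case Lemma~\ref{lem:trans} applies in $B_{3/4}$. So $v\in C^{1,\gamma'}(\overline{B^+_{1/2}})$ for some $\gamma'>0$, and the same holds for $z$ in $\overline{B^-_{1/2}}$ if $\bar\beta>0$. Moreover,
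\begin{equation}\label{eq:flux}
\partial_n\Psi^+(\na v(0))=\begin{cases}\partial_n\Psi^-(\na z(0))&\text{if }\bar\beta>0,\\0&\text{if }\bar\beta=0.\end{cases}
\end{equation}

\textit{Step 3: Convergence up to the free boundary.} We claim that for each $\delta\in(0,1)$ there is $\tau>0$ such that, for large $k$, in $B_{1/4}\cap\{|x_n|\le\tau\}$,
\begin{gather}
\underline P\big(x_n+\e v(x',0)-\e\delta\big)\le u\le\overline P\big(x_n+\e v(x',0)+\e\delta\big),\label{eq:strip}\\
\big|u^--\beta\big(x_n+\e v(x',0)\big)^-\big|\le\delta\kappa .\label{eq:stripneg}
\end{gather}

Fix $y=(y',0)$ with $|y'|\le1/4$. Since $v$ is Lipschitz in $B_{1/2}^+$, we can choose $A\ge64(K+2)$ such that $|v(x)-v(y)|\le\delta+A|x'-y'|^2+Ax_n$ there. Let $A'=n\Lambda^2A$ and
\[
b(x)=3\delta+A|x'-y'|^2-A'(x_n^2+2x_n),\qquad d=x_n+\e\big(v(y)+b\big).
\]
Then $\cM^+(D^2d)\le0$. Write $\overline P=P_{1,\beta_*}$, and let $\varphi=P_{1-N\e,\beta_*}(d)$. By \eqref{eq:cG}, for large $k$,
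\[
\cG\big((1-N\e)\na d\big)-\cG(\beta_*\na d)\le\lambda+(C_A-cN)\e\qquad\text{in }B_1 .
\]
Fix $N$ so that $C_A-cN<0$. Then fix $\tau<1/8$ with $(A+3A'+2N)\tau\le\delta$, and let
\[
D=\{|x'-y'|<1/8,\ -1/8<x_n<\tau\}.
\]

On the top face of $D$ we have $\varphi=x_n+\e(v(y)+b-N\tau)+O(\e^2)$ and $u=x_n+\e v+o(\e)$, so $u\le\varphi$. On the rest of $\partial D$ we have $v(y)+b\ge K+1$ and $Nd\le2N\tau\le1$. So there $\varphi\ge\overline P(x_n+K\e)\ge u$. Lemma~\ref{lem:comp} now gives $u\le\varphi\le\overline P(d)$ in $D$.

The same argument applies with $d=x_n+\e(v(y)-b)$, the slope $1+N\e$, and $\underline P$. It gives $u\ge\underline P(x_n+\e(v(y)-b))$ in $D$. We have $b\le4\delta$ in a neighborhood of $y$ that does not depend on $k$. A finite covering proves \eqref{eq:strip}, after renaming $\delta$ and $\tau$.

If $\mu>0$, then \eqref{eq:stripneg} follows from \eqref{eq:strip}. If $\mu=0$, let $f=(u^-+\beta x_n)/\kappa$ in $B_1\cap\{x_n\le\e\}$, so that $|f|\le2$. This function satisfies $\cM^+(D^2f)\ge0$, and $f=o(1)$ on $\{x_n=\e\}$. It also belongs to $\cS$ in $\{x_n<-\e\}$, and $f\ge-o(1)$ on $\{|x_n|\le\e\}$. We compare $f$ in $\{x_n<\e\}$, and $-f$ in $\{x_n<-\e\}$, with
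\[
o(1)+C\big(|x'-y'|^2-n\Lambda^2(t^2+2t)\big),
\]
where $t=x_n-\e$ and $t=x_n+\e$, respectively. This gives $|f|\le o(1)+C|x_n|$ in $B_{1/4}\cap\{x_n\le\e\}$. Since $\beta\e=o(\kappa)$, we obtain \eqref{eq:stripneg} after decreasing $\tau$.

\textit{Step 4: The new profile.} Since $0\in\Gamma(u)$, \eqref{eq:strip} gives $v(0)=0$. By \eqref{eq:stripneg}, $z$ extends continuously to $B_{1/4}\cap\{x_n=0\}$, with boundary values $\mu v$. Let $q=\na v(0)$. By Lemma~\ref{lem:krylov},
\[
z(x)=\tilde q\cdot x+o(|x|),\qquad\text{where }\tilde q=(\mu q',s)\text{ for some }s\in\R .
\]
For fixed small $t>0$ we have $u(-te_n)\le0$, so $\liminf\beta/\kappa\ge z(-te_n)/t$. Letting $t\to0$, we find $\liminf\beta/\kappa\ge-s$. Define
\[
\nu'=\frac{(\e q',1)}{|(\e q',1)|},\qquad\beta'=(\beta+\kappa s)^+=\beta+\kappa s+o(\kappa),
\]
and let $\alpha'$ be given by \eqref{eq:bern} for $(\beta',\nu')$. Then
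\begin{equation}\label{eq:newneg}
\beta'\nu'=\beta e_n+\kappa\tilde q+o(\kappa).
\end{equation}
The identity $\cG(p)-\cG(a)=a\cdot DW_a(p)+W_p(a)$ gives
\[
\cG\big((1+\e q_n)\nu'\big)-\cG(e_n)=\e\,\partial_n\Psi^+(q)+o(\e),\qquad\cG(\beta'\nu')-\cG(\beta e_n)=\e\,\partial_n\Psi^-(\tilde q)+o(\e).
\]
When $\bar\beta=0$, the second formula holds because its left side is $O(\kappa)=o(\e)$. By \eqref{eq:flux}, the triple $(1+\e q_n,\beta',\nu')$ satisfies \eqref{eq:bern} up to an error $o(\e)$. So \eqref{eq:cG} yields
\begin{equation}\label{eq:newpos}
\alpha'\nu'=e_n+\e q+o(\e).
\end{equation}

Choose $r<1/4$ such that $|v-q\cdot x|\le r/100$ in $B_r^+$ and $|z-\tilde q\cdot x|\le r/100$ in $B_r^-$. Then take $\delta$ and $\tau$ in Step 3 much smaller than $r$. In $\{|x_n|\le\tau\}$ we use \eqref{eq:strip} and \eqref{eq:stripneg}. Outside this strip we use the uniform convergence of $v_k$ and $z_k$. Together with \eqref{eq:newneg} and \eqref{eq:newpos}, this gives in $B_r$, for large $k$,
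\[
\alpha'\big(x\cdot\nu'-\tfrac{\e r}2\big)^+\le u^+\le\alpha'\big(x\cdot\nu'+\tfrac{\e r}2\big)^+,\qquad|u^--\beta'(x\cdot\nu')^-|\le\frac{\kappa r}{20}.
\]
Finally, $\beta'\e/2+\alpha'(\e/2)^4\ge(1-o(1))\kappa/16$. So $u_k$ is $\e_k/2$-flat in $B_r$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
Let $8\eb\le\e_0$ and $y\in\Gamma(u)\cap B_{3/4}$. Then $|y\cdot\nu|\le\eb$, so $u$ is $8\eb$-flat in $B_{1/4}(y)$ with the same triple. Iterating Proposition~\ref{prop:iof}, we find radii $s_j$, with $s_0=1/4$ and $r_0\le s_{j+1}/s_j\le1/2$, such that $u$ is $2^{3-j}\eb$-flat in $B_{s_j}(y)$. Let $(\alpha_j,\beta_j,\nu_j)$ be the corresponding triples. Comparing consecutive bounds for $u^+$ gives
\[
|\alpha_{j+1}\nu_{j+1}-\alpha_j\nu_j|\le C2^{-j}\eb\,\alpha_j .
\]
So $\alpha_j\nu_j$ converges to some $\alpha_y\nu_y$, with $|\nu_y|=1$ and $|\alpha_y\nu_y-\alpha\nu|\le C\eb\alpha$. Let $\gamma\in(0,1)$ satisfy $r_0^\gamma\ge1/2$. Then, for $x\in B_{1/4}(y)$,
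\[
\alpha_y\big((x-y)\cdot\nu_y-C\eb|x-y|^{1+\gamma}\big)^+\le u^+(x)\le\alpha_y\big((x-y)\cdot\nu_y+C\eb|x-y|^{1+\gamma}\big)^+ .
\]
Also $u^-(x)\le C\alpha|x-y|$, because $\beta_j<\alpha_j$.

These bounds hold at every $y\in\Gamma(u)\cap B_{3/4}$. Together with \eqref{eq:flat}, they show for small $\eb$ that $\{u>0\}\cap B_{1/2}$ is a $C^{1,\gamma}$ epigraph in the direction $\nu$.

Finally, let $x\in B_{1/2}\setminus\Gamma(u)$ and $d=\dist(x,\Gamma(u))$. The bounds above, or \eqref{eq:flat} when $d\ge1/8$, give $|u|\le C\alpha d$ in $B_d(x)$. If $u(x)>0$, they also show that $u$ is within $C\eb\alpha d$ of an affine function with gradient $\alpha\nu$ in $B_d(x)$. Both gradient bounds now follow from \eqref{eq:interior} and interpolation, once $\eb$ is small enough.
\end{proof}

\end{document}
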